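\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}

\begin{document}

\title[Concentration along classical trajectories]
{Infinite-time concentration of attractive Bose-Einstein condensates along classical trajectories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the planar attractive Gross-Pitaevskii equation in a smooth, time-independent trap $V$. Its positive excited states concentrate as the interaction strength $a$ approaches the critical values $ka_*$. We study the dynamics exactly at these values. We construct global solutions with $k$ peaks which follow prescribed Newtonian trajectories for all positive times and shrink exponentially, according to the Hill equation $\ddot h+\Delta V h=0$. The trajectories may be stationary, periodic or chaotic. In particular, every critical point with $\Delta V<0$ carries a solution of minimal mass which blows up in infinite time, and any number of peaks can collapse into a generic local maximum. For one peak, we also prove that these laws are necessary and obtain local uniqueness, in a class of solutions with small remainder.

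The main difficulty is that the radiation cannot leave the trap and travels between the peaks at unbounded speed. It is controlled by an almost conserved number of quasi-particles.
\end{abstract}

\maketitle

\section{Introduction}

A planar Bose-Einstein condensate with attractive interactions is described by the Gross-Pitaevskii equation. After multiplying the normalized wave function by the square root of the interaction strength $a>0$, this equation reads
\begin{equation}\label{GP}
i\partial_t\psi=-\Delta\psi+V(x)\psi-|\psi|^2\psi\quad\text{in }\R^2,\qquad \int_{\R^2}|\psi|^2=a.
\end{equation}
We make the usual assumption on the trap.

\medskip
\noindent\textbf{($V$).} \emph{$V\in C^\infty(\R^2)$, $V\ge0$, $V(x)\to\infty$ as $|x|\to\infty$, and the derivatives of $V$ of order at least two are bounded.}
\medskip

Then \eqref{GP} is locally well posed in $\Sigma=\{u\in H^1:V^{1/2}u\in L^2\}$, the Strichartz estimates hold on bounded time intervals, and the mass and the energy
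\[
E(\psi)=\int_{\R^2}\Bigl(|\nabla\psi|^2+V|\psi|^2-\frac12|\psi|^4\Bigr)
\]
are conserved; see \cite{Oh} and \cite[Section 9.2]{Caz}. Let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^3$ in $H^1(\R^2)$, and set $a_*=\int Q^2$. If $a<a_*$, all solutions are bounded in $\Sigma$ \cite{Z}, and there are ground states, which concentrate as $a\nearrow a_*$ \cite{GS}. For excited states, Luo, Peng and Yan showed that all the numbers $ka_*$ are critical.

\medskip
\noindent\textbf{Theorem A.} (\cite{LPY}) \emph{Let $\Gamma$ be a finite union of disjoint closed curves on which $\nabla V=0$ and the second normal derivative of $V$ does not vanish. Let $x_1,\dots,x_k$ be distinct non-degenerate critical points of $\Delta V|_\Gamma$. Then there are standing waves concentrating at $x_1,\dots,x_k$ as $a\nearrow ka_*$ if $\sum_j\Delta V(x_j)>0$, and as $a\searrow ka_*$ if $\sum_j\Delta V(x_j)<0$.}
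\medskip

In Theorem A the peaks are at rest, and concentration takes place only along a family of different values of $a$. We ask what happens at $a=ka_*$ itself.

\smallskip
\noindent\emph{\textup{(I)} Can a single global solution concentrate as $t\to\infty$?}

\noindent\emph{\textup{(II)} Where do its peaks go, and how fast do they shrink?}

\noindent\emph{\textup{(III)} Do these data determine the solution?}
\smallskip

Concentration in \emph{finite} time at these masses has been studied extensively; see \cite{Me1,Me2,RS}, and \cite{BCD,Mat} for equations with a potential. There a smooth potential is a lower order term. Much less is known in infinite time. For $V=0$ and $k\ge2$, Martel and Rapha\"el \cite{MR} found solutions whose gradient grows logarithmically. For $V=-|x|^2$, the lens transform gives explicit solutions that concentrate exponentially \cite{Car}. Neither potential is a trap. In a harmonic trap, slow growth has been produced for the linear equation by adding a time-dependent potential \cite{FR}.

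It is also known that a narrow soliton follows Newton's equation, but on a finite time interval \cite{BJ,FGJS,JFGS}. The solutions in \cite{NR} do so for all large times, and they escape to infinity, where the potential vanishes.

Our answer involves Newton's equation coupled to a Hill equation:
\begin{equation}\label{NH}
\ddot x=-2\nabla V(x),\qquad \ddot h+\Delta V(x(t))\,h=0,\qquad t\ge0.
\end{equation}
We consider solutions $(x_j,h_j)$, $j=1,\dots,k$, with the following properties, for some $\gamma>0$, $\beta\in(0,2\gamma)$ and $\alpha\in[0,\min\{\beta,\gamma\})$.

\medskip
\noindent\textbf{($T_1$).} \emph{$0<h_j(s)\le Ce^{-\gamma(s-t)}h_j(t)$ for $s\ge t\ge0$.}

\smallskip
\noindent\textbf{($T_2$).} \emph{For every continuous $f=O(e^{-\beta t})$, the equation $\ddot\xi+2\nabla^2V(x_j)\xi=f$ has a solution $\xi=O(e^{-\beta t})$.}

\smallskip
\noindent\textbf{($T_3$).} \emph{$|x_i(t)-x_j(t)|\ge ce^{-\alpha t}$ for $i\ne j$.}
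\medskip

By comparison, a solution $h_j$ satisfying ($T_1$) exists if $\Delta V\le-\gamma^2$ along $x_j$. Condition ($T_2$) asks for neither stability nor non-degeneracy. By Floquet theory, it holds for every equilibrium and every periodic orbit, apart from finitely many $\beta$. It also holds on hyperbolic sets for small $\beta$; see Appendix B.

A peak with center $q$, momentum $p$, chirp $b$, width $\ell$ and phase $\theta$ is the function
\begin{equation}\label{peak}
Q_Z(x)=\frac1\ell\, e^{iS}Q(y),\qquad y=\frac{x-q}{\ell},\qquad S=\theta+p\cdot(x-q)+b|x-q|^2,
\end{equation}
where $Z$ stands for the parameters. Our main result is the following.

\begin{Thm}\label{th1}
Assume \textup{($V$)} and \textup{($T_1$)--($T_3$)}. For every small $\eps>0$, problem \eqref{GP} with $a=ka_*$ has a solution $\psi\in C([0,\infty);\Sigma)$ such that, for all $t\ge0$,
\[
\Bigl\|\psi(t)-\sum_{j=1}^kQ_{Z_j(t)}\Bigr\|_\Sigma\le C\eps^3e^{-3\gamma t},\qquad
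|q_j(t)-x_j(t)|+\Bigl|\frac{\ell_j(t)}{\eps h_j(t)}-1\Bigr|\le C\eps^2e^{-\beta t}.
\]
Here $p_j=\dot q_j/2$ and $b_j=\dot\ell_j/(4\ell_j)$ are bounded. In particular, as $t\to\infty$,
\[
|\psi(t)|^2-a_*\sum_{j=1}^k\delta_{x_j(t)}\rightharpoonup0,\qquad
\int_{\R^2}|\nabla\psi(t)|^2\sim\frac{a_*}{\eps^2}\sum_{j=1}^k\frac1{h_j(t)^2}.
\]
\end{Thm}

The peaks may shrink at different exponential rates. To our knowledge, these are the first unbounded global solutions of \eqref{GP} in a smooth time-independent trap. We single out three consequences.

\begin{Thm}\label{th2}
Assume \textup{($V$)}.

\textup{(i)} If $\nabla V(x_0)=0$ and $\Delta V(x_0)<0$, there is a solution on $[0,\infty)$ with $a=a_*$ such that
\[
|\psi(t)|^2\rightharpoonup a_*\delta_{x_0},\qquad \|\nabla\psi(t)\|_{L^2}\sim Ce^{t\sqrt{-\Delta V(x_0)}}.
\]

\textup{(ii)} If moreover $\nabla^2V(x_0)$ has two distinct negative eigenvalues, then for every $k$ there is a solution with $a=ka_*$, the same rate of growth, and $|\psi(t)|^2\rightharpoonup ka_*\delta_{x_0}$.

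\textup{(iii)} There are a trap and two disjoint discs with the following property. For every infinite reduced word in the two loops around the discs, there is a solution with $a=a_*$ whose peak shrinks exponentially and winds around the discs according to this word.
\end{Thm}

Thus, in any trap as in (i), $a_*$ is the least interaction strength for which blow-up in infinite time occurs. The critical point in (i) may be degenerate. On a curve of maxima as in Theorem A, every point is a concentration point, whereas standing waves select the critical points of $\Delta V|_\Gamma$ \cite{LPY}.

For the converse, call $\psi\in C([t_0,\infty);\Sigma)$ a \emph{pure one-peak solution} if it solves \eqref{GP} and there are continuous parameters, with $q,p,b$ bounded and $\ell=O(e^{-\gamma t})$ for some $\gamma>0$, such that
\begin{equation}\label{pure}
\|\psi-Q_Z\|_{L^2}+\ell\|\psi-Q_Z\|_\Sigma=o(\ell^2)\qquad\text{as }t\to\infty.
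\end{equation}
The solutions of Theorem \ref{th1} with $k=1$ are pure.

\begin{Thm}\label{th3}
Assume \textup{($V$)}.

\textup{(i)} The parameters of a pure one-peak solution can be chosen so that the error in \eqref{pure} is $O(\ell^4)$ and
\[
\ddot q=-2\nabla V(q)+O(\ell^2),\qquad \ddot\ell+\Delta V(q)\,\ell=O(\ell^3).
\]
In particular, no such solution exists if $\Delta V>0$ in $\R^2$.

\textup{(ii)} Let $(x,h)$ satisfy \eqref{NH}, \textup{($T_1$)} and \textup{($T_2$)}, and suppose that the solution $\xi$ in \textup{($T_2$)} is unique. Let $\eps>0$. Then two pure one-peak solutions with $q=x+O(e^{-\beta t})$ and $\ell/h\to\eps$ coincide up to a constant phase.
\end{Thm}

The assumptions in (ii) hold, from some time on, for every trajectory which converges to a non-degenerate local maximum. We do not prove that every concentrating solution of mass $a_*$ is pure, and we do not treat uniqueness for $k\ge2$.

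We solve backwards from an approximate solution, following Merle \cite{Me1}, and use modulated profiles in the spirit of Rapha\"el and Szeftel \cite{RS}. The usual localized energy method meets an obstacle here. Radiation of wavelength $\ell$ moves between the peaks at speed $1/\ell$, so cutting off the mass creates relative errors of order $1/\ell$, which grow exponentially. We use instead the number of quasi-particles, in the sense of Bogoliubov \cite{Bo}. It differs from the mass of the radiation by a term localized at each peak. Hence it needs no cut-off, and its relative variation is $O(\ell^2)$.

In Section 2 we construct the approximate solutions. The linear estimates are given in Section 3, existence is proved in Section 4, and Theorem \ref{th3} is proved in Section 5.

We write $H=-\Delta+V$, $\la u,v\ra=\operatorname{Re}\int u\bar v$, $\|u\|=\|u\|_{L^2}$, $\la y\ra=(1+|y|^2)^{1/2}$, and
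\[
\mathcal N(\psi)=-i\partial_t\psi+H\psi-|\psi|^2\psi.
\]
The approximation has a large order $n$. \emph{Constants $C$ in exponents never depend on $n$.} Multiplicative constants may depend on $n$, and the small parameter is chosen last.

\section{Approximate solutions and the location of the peaks}

Let $W\varphi=2Q^2\varphi+Q^2\bar\varphi$ and $L=-\Delta+1-W$. On real and imaginary parts, $L$ acts as $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. By \cite{W,K}, its kernel is spanned by $\partial_1Q,\partial_2Q,iQ$. On the orthogonal complement, $L^{-1}$ preserves the Schwartz class. Put $\Lambda=1+y\cdot\nabla$, and let $\varrho$ be the radial solution of $L_+\varrho=|y|^2Q$. Then
\begin{equation}\label{alg}
L_+\Lambda Q=-2Q,\qquad L_-(|y|^2Q)=-4\Lambda Q,\qquad L_-(yQ)=-2\nabla Q,
\end{equation}
and, with $B=\frac14\int|y|^2Q^2$,
\begin{equation}\label{pair}
\la Q,\Lambda Q\ra=0,\qquad \la|y|^2Q,\Lambda Q\ra=-4B,\qquad \la\varrho,Q\ra=2B.
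\end{equation}

We add a parameter $\kappa$, which changes the mass, and write $z=(q,p,b,\kappa)$, $Z=(z,\ell,\theta)$. Given functions $f(z,\ell)\in\R^2$ and $g(z,\ell)\in\R$, let $X$ be the vector field of the system
\begin{equation}\label{X}
\begin{aligned}
&\dot q=2p,&&\dot p=-\nabla V(q)+f,&&\dot\kappa=-16b\kappa,\\
&\dot\ell=4b\ell,&&\dot b=-4b^2+g,&&\dot\theta=\ell^{-2}+|p|^2-V(q).
\end{aligned}
\end{equation}
Note that $\ddot\ell=4g\ell$ and that $\kappa\ell^4$ is conserved. Along \eqref{X}, the chain rule gives, for any $\varphi(t,y)$,
\begin{equation}\label{frame}
\ell^3e^{-iS}(-i\partial_t+H)\bigl(\ell^{-1}e^{iS}\varphi\bigr)=-i\ell^2\partial_t\varphi-\Delta\varphi+\varphi+\mathcal V\varphi,
\end{equation}
where
\[
\mathcal V=\ell^2\bigl[V(q+\ell y)-V(q)-\ell\nabla V(q)\cdot y\bigr]+\ell^3f\cdot y+\ell^4g|y|^2.
\]
We look for
\[
\Psi(Z)=\ell^{-1}e^{iS}w,\quad w=Q+\sum_{j=4}^n\ell^jw_j(z;y),\quad f=\sum_{j=4}^n\ell^{j-3}f_j(z),\quad g=\sum_{j=4}^n\ell^{j-4}g_j(z).
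\]
The residual is $\mathcal R(Z)=-iD\Psi\,X+H\Psi-|\Psi|^2\Psi$, where $D$ is the differential in $Z$. For functions of $y$, the symbol $O(\ell^j)$ refers to the Schwartz topology. All estimates are uniform for $z$ in a compact set.

\begin{Prop}\label{profile}
There are smooth $f_j,g_j$, and Schwartz functions $w_j$ depending smoothly on $z$, such that
\begin{equation}\label{res}
\|\mathcal R\|+\|D\mathcal R\|=O(\ell^{n-2}),\qquad \|w\|^2=a_*-B\kappa\ell^4+O(\ell^{n+1}),
\end{equation}
and
\begin{equation}\label{fg}
f=O(\ell^2),\qquad g=\tfrac14\bigl(\kappa-\Delta V(q)\bigr)+O(\ell^2).
\end{equation}
Moreover, $\partial_\kappa w_4=-\varrho/4$, and $w_4,w_5$ do not depend on $p,b$.
\end{Prop}

\begin{proof}
By \eqref{frame}, $\mathcal R=\ell^{-3}e^{iS}R$ with
\[
R=-i\ell^2Xw-\Delta w+w-|w|^2w+\mathcal Vw.
\]
The coefficient of $\ell^j$ in $R$ vanishes if
\begin{equation}\label{rec}
Lw_j+(f_j\cdot y)Q+g_j|y|^2Q=F_j,
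\end{equation}
where the Schwartz function $F_j$ involves only unknowns of index less than $j$.

Suppose these have been chosen, and truncate the sums at $j-1$. Then $R=-\ell^jF_j+O(\ell^{j+1})$ and $\|w\|^2=a_*-B\kappa\ell^4+O(\ell^j)$. Since $X(\kappa\ell^4)=0$ and $X$ preserves the order in $\ell$,
\[
\la R,iw\ra=-\tfrac12\ell^2X\|w\|^2=O(\ell^{j+2}).
\]
Hence $\la F_j,iQ\ra=0$. Choose $f_j$ so that $F_j-(f_j\cdot y)Q$ is orthogonal to $\nabla Q$. For every $g_j$, equation \eqref{rec} then has a unique solution $w_j\perp\ker L$, and its derivative with respect to $g_j$ is $-\varrho$. As $\la\varrho,Q\ra\ne0$, exactly one value of $g_j$ gives the required coefficient of $\ell^j$ in $\|w\|^2$. This completes the induction. By Taylor's formula, $R$, $\partial_zR$ and $\ell\partial_\ell R$ are $O(\ell^{n+1})$, which gives \eqref{res}.

The function $F_4=-\frac12\nabla^2V(q)[y,y]Q$ is even, so $f_4=0$. The radial part of $w_4$ is $-(g_4+\frac14\Delta V)\varrho$. Thus $2\la w_4,Q\ra=-B\kappa$ means $g_4=\frac14(\kappa-\Delta V)$. Finally, $F_5=-\frac16\nabla^3V(q)[y,y,y]Q$ is odd, so $\la w_5,Q\ra=0$ means $g_5=0$.
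\end{proof}

By ($V$) and \eqref{fg}, we have $|\mathcal V|\le C\ell^4\la y\ra^2$. Apart from the factor $\ell^{-1}e^{iS}$, the derivatives of $\Psi$ are
\begin{equation}\label{tan}
\begin{aligned}
&\partial_\theta:\ iQ+O(\ell), &&\partial_p:\ \ell\,(iyQ+O(\ell)), &&\partial_b:\ \ell^2(i|y|^2Q+O(\ell)),\\
&\partial_\ell:\ -\ell^{-1}(\Lambda Q+O(\ell)), &&\partial_q:\ -\ell^{-1}(\nabla Q+O(\ell)), &&\partial_\kappa:\ -\tfrac14\ell^4(\varrho+O(\ell)).
\end{aligned}
\end{equation}
Their leading terms form the set
\[
\mathcal Z=\{iQ,\ iy_1Q,\ iy_2Q,\ i|y|^2Q,\ \Lambda Q,\ \partial_1Q,\ \partial_2Q,\ \varrho\}.
\]

We now locate the peaks. Let $C^r_\beta$ be the space of functions on $[0,\infty)$ whose derivatives up to order $r$ are continuous and $O(e^{-\beta t})$, with the weighted supremum norm. If $(x,h)$ solves \eqref{NH}, then $x,\dot x$ are bounded by ($V$). If also $h>0$, then $\dot h/h$ is a global solution of $\dot r=-r^2-\Delta V(x)$. Hence it is bounded, and $h\ge ce^{-Ct}$.

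\begin{Lem}\label{ode}
Let $(x,h)$ satisfy \eqref{NH}, \textup{($T_1$)} and \textup{($T_2$)}. For small $\eps>0$, system \eqref{X} has a solution on $[0,\infty)$ with $\kappa=0$, $q=x+\xi$, $\ell=\eps he^u$ and $\|(\xi,u)\|_{C^2_\beta}\le C\eps^2$.
\end{Lem}

\begin{proof}
By \eqref{fg}, the equations are
\begin{equation}\label{red}
\begin{aligned}
\ddot\xi+2\nabla V(x+\xi)-2\nabla V(x)&=\ell^2G_1,\\
h^{-2}\frac{d}{dt}(h^2\dot u)+\dot u^2+\Delta V(x+\xi)-\Delta V(x)&=\ell^2G_2,
\end{aligned}
\end{equation}
with $G_1,G_2$ smooth in $(q,p,b,\ell)$. Since $\beta<2\gamma$, the right side is a map $C^2_\beta\to C^0_\beta$ whose $C^1$ norm near zero is $O(\eps^2)$.

The derivative $\mathcal D$ of the left side at zero is triangular. Its first diagonal entry is onto by ($T_2$), and has a finite-dimensional kernel. Its second diagonal entry is an isomorphism: by ($T_1$), its inverse on $F\in C^0_\beta$ is given by
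\[
\dot u(t)=-h(t)^{-2}\int_t^\infty h^2F,\qquad u(\infty)=0.
\]
The implicit function theorem gives $(\xi,u)$, and $\theta$ is found by integration.
\end{proof}

\section{Some estimates for the linearized problem}

Set $\delta(t)=\eps e^{-\gamma t}$. In this section $Z_1,\dots,Z_k$ solve \eqref{X} with $\kappa_j=0$, the $z_j$ stay in a fixed compact set, and
\begin{equation}\label{set}
\delta^C\le\ell_j\le C\delta,\qquad |q_i-q_j|\ge c\,\delta^{\alpha/\gamma}\quad(i\ne j).
\end{equation}
Under ($T_1$)--($T_3$), the solutions of Lemma \ref{ode} satisfy this, because $\alpha<\beta$.

Let $\Psi_j=\Psi(Z_j)$, $U=\sum_j\Psi_j$ and $y_j=(x-q_j)/\ell_j$. For $i\ne j$ we have
\begin{equation}\label{sep}
\la y_i\ra\la y_j\ra\ge c\,\delta^{\alpha/\gamma-1}.
\end{equation}
As $\alpha<\gamma$, products of different peaks are smaller than every power of $\delta$. So \eqref{res} gives $\|\mathcal N(U)\|\le\delta^{n-C}$. The function $U+v$ solves the equation in \eqref{GP} if and only if
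\begin{equation}\label{veq}
\mathcal Lv=-\mathcal N(U)+\mathcal Q(v),
\end{equation}
where
\[
\mathcal Lv=-i\partial_tv+Hv-2|U|^2v-U^2\bar v,\qquad \mathcal Q(v)=2U|v|^2+\bar Uv^2+|v|^2v.
\]

The next lemma, proved in Appendix A, provides the number of quasi-particles for one peak.

\begin{Lem}\label{K}
There is a symmetric real-linear operator $K$ on $L^2(\R^2)$ such that:

\textup{(a)} $\la y\ra^MK\la y\ra^M$ is bounded on $L^2$ for every $M$;

\textup{(b)} $\|\varphi\|^2+\la K\varphi,\varphi\ra$ is conserved by the equation $i\partial_s\varphi=L\varphi$;

\textup{(c)} $\|\varphi\|^2+\la K\varphi,\varphi\ra\ge c\|\varphi\|^2-C\sum_{e\in\mathcal Z}\la\varphi,ie\ra^2$, for some $c\in(0,1)$.
\end{Lem}

We use (b) in the following form. Suppose that $i\partial_s\varphi=L\varphi+r$, where $\varphi$, $\la y\ra^{-M}\nabla\varphi$ and $\la y\ra^{-M}r$ are continuous in $s$ with values in $L^2$. Then
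\begin{equation}\label{Kid}
\frac d{ds}\la K\varphi,\varphi\ra=-2\la iQ^2\bar\varphi,\varphi\ra-2\la K\varphi,ir\ra.
\end{equation}
If $r\in L^2$, this follows from Duhamel's formula by subtracting the identity for $\|\varphi\|^2$ from that in (b). In general, apply it to $\chi(y/R)\varphi$ with a cut-off $\chi$, and let $R\to\infty$ using (a).

Given $v$, define $\varphi_j$ by $v=\ell_j^{-1}e^{iS_j}\varphi_j(y_j)$, so that $\|\varphi_j\|=\|v\|$. Put
\[
\mathcal F=\|v\|^2+\sum_{j=1}^k\la K\varphi_j,\varphi_j\ra.
\]

\begin{Lem}\label{F}
Let $v$ be continuous in $\Sigma$, and let $\mathcal Lv=F$ with $F$ continuous in $L^2$. For small $\eps$,
\begin{equation}\label{F1}
|\dot{\mathcal F}|\le C\delta^2\|v\|^2+C\|v\|\|F\|,
\end{equation}
\begin{equation}\label{F2}
\|v\|^2\le C\mathcal F+C\sum_{j=1}^k\sum_{e\in\mathcal Z}\la\varphi_j,ie\ra^2.
\end{equation}
\end{Lem}

\begin{proof}
By \eqref{frame}, $i\ell_j^2\partial_t\varphi_j=L\varphi_j+r_j$. The term $r_j$ collects $\mathcal V\varphi_j$, the contribution of $w-Q=O(\ell_j^4)$, the other peaks, and $F$. By \eqref{sep}, for large $M$,
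\[
\ell_j^{-2}\|\la y\ra^{-M}r_j\|\le C\delta^2\|v\|+\|F\|.
\]
So \eqref{Kid}, with $ds=\ell_j^{-2}dt$, gives
\[
\frac d{dt}\la K\varphi_j,\varphi_j\ra=-\frac2{\ell_j^2}\la iQ^2\bar\varphi_j,\varphi_j\ra+O\bigl(\delta^2\|v\|^2+\|v\|\|F\|\bigr).
\]
On the other hand,
\[
\frac d{dt}\|v\|^2=2\la iU^2\bar v+iF,v\ra=\sum_j\frac2{\ell_j^2}\la iQ^2\bar\varphi_j,\varphi_j\ra+O\bigl(\delta^2\|v\|^2+\|v\|\|F\|\bigr).
\]
The terms of order $\ell_j^{-2}$ cancel, and \eqref{F1} follows.

For small $\eps$ the balls $\{|y_j|\le R\}$ are disjoint. By (a), replacing $\varphi_j$ with $\varphi_j1_{|y|\le R}$ changes $\la K\varphi_j,\varphi_j\ra$ and $\la\varphi_j,ie\ra^2$ by $O(R^{-1})\|v\|^2$. Hence (c) gives
\[
\la K\varphi_j,\varphi_j\ra\ge-(1-c)\int_{|y_j|\le R}|v|^2dx-C\sum_e\la\varphi_j,ie\ra^2-CR^{-1}\|v\|^2.
\]
Summing over $j$ and fixing a large $R$, we get \eqref{F2}.
\end{proof}

\begin{Prop}\label{lin}
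There are $C_0,m_0,n_0$ with the following property. Let $m\ge m_0$, $n\ge n_0$, and let $\eps$ be small. Let $v,F$ be as in Lemma \ref{F} on $[t_1,T]$, where $t_1\ge0$. Suppose that either $v(T)=0$, or $T=\infty$ and $\|v\|=O(\delta^m)$. Then, with $C$ independent of $\eps,t_1,T$,
\[
\sup_{t_1\le t<T}\delta^{-m}\|v(t)\|\le C\sup_{t_1\le t<T}\delta(t)^{-m-C_0}\int_t^{\min\{t+1,T\}}\|F\|.
\]
\end{Prop}

\begin{proof}
Call the two suprema $A_v$ and $A_F$. Fix $j$ and set $c_\nu=\la v,i\partial_\nu\Psi_j\ra$, where $\nu$ runs over the eight parameters. Then
\begin{equation}\label{c}
\dot c_\nu=\la F,\partial_\nu\Psi_j\ra-\la v,\mathcal L\partial_\nu\Psi_j\ra.
\end{equation}
Differentiating the definition of $\mathcal R$ in $Z$, we find that, up to products of different peaks,
\begin{equation}\label{Ltan}
\mathcal L\partial_\nu\Psi_j=iD\Psi_j\,\partial_\nu X+\partial_\nu\mathcal R.
\end{equation}
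Therefore
\[
\dot c_\nu=-\sum_\mu c_\mu\,\partial_\nu X^\mu+O\bigl(\delta^{n-C}\|v\|+\delta^{-C}\|F\|\bigr).
\]
Since $\partial_\theta X=0$, the component $c_\theta$ is estimated by direct integration from $T$. The coefficient $\partial_\ell X^\theta=-2\ell_j^{-3}$ multiplies only $c_\theta$. By \eqref{fg}, all the other coefficients are bounded independently of $n$ when $\eps$ is small. Gronwall's inequality costs a factor $e^{C(s-t)}$, which is dominated by the decay of $\delta^m$ if $m_0$ is large. For the same reason there is no boundary term when $T=\infty$. We obtain
\[
|c_\nu(t)|\le C\bigl(\delta^{n-C}A_v+\delta^{C_0-C}A_F\bigr)\delta^m.
\]
By \eqref{tan}, $|\la\varphi_j,ie\ra|\le\delta^{-C}\max_\nu|c_\nu|+C\delta\|v\|$ for $e\in\mathcal Z$. For large $n_0$ and $C_0$, this is at most $C(\eps A_v+A_F)\delta^m$.

Integrating \eqref{F1} from $T$ gives $\mathcal F\le C(\eps^2A_v^2+A_vA_F)\delta^{2m}$. Now \eqref{F2} yields $A_v^2\le C(\eps^2A_v^2+A_vA_F+A_F^2)$, and the result follows.
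\end{proof}

\section{The existence of peak solutions}

We keep the setting of Section 3. The energy is used only to bound the gradient.

\begin{Lem}\label{en}
Let $\psi=U+v$ be a solution with $E(\psi)=E(U(T))$, understood as a limit if $T=\infty$. If $t\le T$, $1\le m\le n$ and $\|v(t)\|\le\delta^m$, then $\|v(t)\|_\Sigma\le\delta^{m/2-C}$.
\end{Lem}

\begin{proof}
We have $\frac d{dt}E(U)=2\la\mathcal N(U),\partial_tU\ra=O(\delta^{n-C})$. Hence $E(U+v)-E(U)=O(\delta^{n-C})$ at time $t$. Expanding the left side, we get
\[
\int\bigl(|\nabla v|^2+V|v|^2\bigr)\le\delta^{n-C}+\delta^{-C}\|v\|+C\int|v|^4.
\]
The last term is at most $C\|v\|^2\|\nabla v\|^2$ and can be absorbed.
\end{proof}

By the Gagliardo-Nirenberg inequalities,
\begin{equation}\label{Qv}
\|\mathcal Q(v)\|\le C\|v\|\bigl(\|U\|_{L^\infty}\|\nabla v\|+\|\nabla v\|^2\bigr).
\end{equation}

\begin{proof}[\textbf{Proof of Theorem \ref{th1}}]
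Take $m$ large, $n=2m$, and the $Z_j$ from Lemma \ref{ode}. For $T>0$, let $\psi_T=U+v$ be the solution with $v(T)=0$.

Consider an interval $[t_1,T]\subset[0,T]$ on which $\psi_T$ exists and $\|v\|\le\delta^m$. By Lemma \ref{en} and \eqref{Qv}, the right side of \eqref{veq} has norm at most $\delta^{3m/2-C}$. Proposition \ref{lin} then gives
\[
\|v(t)\|\le C\eps^{m/2-C-C_0}\,\delta^m\le\tfrac12\delta^m.
\]
Lemma \ref{en} also excludes blow-up as long as $\|v\|\le\delta^m$. By continuity, $\psi_T$ exists on $[0,T]$ and satisfies
\begin{equation}\label{unif}
\|\psi_T-U\|\le\delta^m,\qquad\|\psi_T-U\|_\Sigma\le\delta^{m/2-C}.
\end{equation}

On bounded time intervals, $\psi_T$ is bounded in $\Sigma$ and $\partial_t\psi_T$ is bounded in $\Sigma^*$. The embedding $\Sigma\subset L^2\cap L^4$ is compact. So, along a sequence $T\to\infty$, the functions $\psi_T$ converge to a weak solution $\psi$ satisfying \eqref{unif}. By uniqueness for the Cauchy problem, $\psi\in C([0,\infty);\Sigma)$. Its mass is $\lim_{t\to\infty}\|U(t)\|^2=ka_*$. Finally,
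\[
\|\Psi_j-Q_{Z_j}\|+\ell_j\|\Psi_j-Q_{Z_j}\|_\Sigma\le C\ell_j^4.
\]
For large $m$ this proves the theorem, and also \eqref{pure} when $k=1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th2} (i) and (ii)}]
Let $\gamma=\sqrt{-\Delta V(x_0)}$. For (i), take $x\equiv x_0$ and $h=e^{-\gamma t}$. Condition ($T_2$) holds whenever $-\beta^2/2$ is not an eigenvalue of $\nabla^2V(x_0)$.

Now let $\nabla^2V(x_0)$ have eigenvalues $-A_1,-A_2$ with $0<A_1\le A_2$, so that $\gamma^2=A_1+A_2$. The equilibrium $x_0$ is hyperbolic, with exponents $\pm\sqrt{2A_1}$ and $\pm\sqrt{2A_2}$. A trajectory converging to $x_0$ does so exponentially. The Hill equation therefore has a solution $h\sim e^{-\gamma t}$, and ($T_1$) holds after a shift of time. Take $\beta\in(\sqrt2\gamma,2\gamma)$. Then $\beta>\sqrt{2A_2}$, so integration from infinity gives a unique solution in ($T_2$).

If $A_1<A_2$, put $\alpha=\sqrt{2A_1}<\gamma$. On the stable manifold there is a trajectory $x(t)=x_0+e^{-\alpha t}(e_1+o(1))$ with $e_1\ne0$. For large $t_0$, the trajectories $x_j(t)=x(t+t_0+j)$, $j=1,\dots,k$, satisfy ($T_3$). Theorem \ref{th1} now gives (ii).
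\end{proof}

\section{Local uniqueness}

In this section $k=1$, $\delta=e^{-\gamma t}$, and $t$ is large. A shift of time supplies the small parameter of Section 3.

\begin{Prop}\label{rig}
Let $\psi$ be a pure one-peak solution. For every large $n$, there is a solution $Z^*$ of \eqref{X} with $\kappa=0$ such that
\[
\|\psi-\Psi(Z^*)\|\le\delta^{n-C},\qquad\|\psi-\Psi(Z^*)\|_\Sigma\le\delta^{n/2-C}.
\]
Its center and width differ from those in \eqref{pure} by $o(\ell^3)$, its momentum and chirp by $o(1)$, and $\ell\ge\delta^C$.
\end{Prop}

\begin{proof}
\textbf{Step 1: Modulation.} Keep $\kappa=0$. We adjust the other seven parameters so that $v=\psi-\Psi(Z)$ satisfies
\[
c_\nu=\la v,i\partial_\nu\Psi\ra=0\qquad\text{for all }\nu\ne\theta.
\]
Consider the pairings $\la\partial_\mu\Psi,i\partial_\nu\Psi\ra$ for $\mu\ne\kappa$ and $\nu\ne\theta$, with the vectors normalized in $L^2$. By \eqref{tan} and \eqref{pair}, this matrix converges as $\ell\to0$ to an invertible one. Indeed, $\partial_q$ and $\partial_p$ pair with each other, and the remaining block is triangular. Since $w_4,w_5$ do not depend on $p,b$, we also have
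\begin{equation}\label{second}
\|\partial_\mu\partial_\nu\Psi\|\le C\|\partial_\mu\Psi\|\,\|\partial_\nu\Psi\|\qquad(\mu\ne\kappa).
\end{equation}
The implicit function theorem therefore gives $C^1$ parameters, with $Z_\mu$ changed by $o(\ell^2)/\|\partial_\mu\Psi\|$. In particular $b$ changes by $o(1)$, and we still have $\|v\|+\ell\|v\|_\Sigma=o(\ell^2)$.

By \eqref{pure}, $\|\psi\|^2=a_*$. Hence \eqref{res} gives
\begin{equation}\label{cth}
c_\theta=-\la v,\Psi\ra=\tfrac12\|v\|^2+O(\ell^{n+1}).
\end{equation}
Put $\sigma=\dot Z-X(Z)$ and $|\sigma|_*=\sum_\mu|\sigma_\mu|\,\|\partial_\mu\Psi\|$. Note that $\sigma_\kappa=0$. Then
\[
\mathcal Lv=F:=iD\Psi\,\sigma-\mathcal R+\mathcal Q(v),
\]
and $\|\mathcal Q(v)\|=o(1)\|v\|$ by \eqref{Qv}. Formula \eqref{Ltan} now has the additional term $-i(D\partial_\nu\Psi)\sigma$. Thus \eqref{c} gives, for $\nu\ne\theta$,
\[
\la F,\partial_\nu\Psi\ra=c_\theta\,\partial_\nu X^\theta+\la v,\partial_\nu\mathcal R-i(D\partial_\nu\Psi)\sigma\ra.
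\]
Here $|\partial_\nu X^\theta|\le C\ell^{-2}\|\partial_\nu\Psi\|$. Inverting the same matrix and using \eqref{second} and \eqref{cth}, we get
\begin{equation}\label{sig}
|\sigma|_*+\|F\|\le o(1)\|v\|+\ell^{n-C}.
\end{equation}

\textbf{Step 2: Decay of the remainder.} Since $\sigma\ne0$, the right side of \eqref{frame} has the additional terms
\[
\ell^2\bigl[\sigma_\theta-p\cdot\sigma_q+\ell(\sigma_p-2b\sigma_q)\cdot y+\ell^2\sigma_b|y|^2\bigr]\varphi+i\ell\,\sigma_q\cdot\nabla\varphi+i\ell\,\sigma_\ell\Lambda\varphi.
\]
After multiplication by $\la y\ra^{-2}$, their $L^2$ norm is at most $C\ell^2|\sigma|_*$. So the proof of Lemma \ref{F} applies, with $\|F\|$ replaced by $\|F\|+|\sigma|_*$. By \eqref{tan}, \eqref{cth} and \eqref{sig},
\[
\|v\|^2\le C\mathcal F+C\ell^{2n},\qquad |\dot{\mathcal F}|\le o(1)\|v\|^2+\ell^{n-C}\|v\|.
\]
For large $t$ this gives $\dot{\mathcal F}+\gamma\mathcal F\ge-\delta^{2n-C}$. As $|\mathcal F|\le C\ell^4$, we have $e^{\gamma t}\mathcal F\to0$. Integrating from infinity, we obtain $\|v\|+|\sigma|_*\le\delta^{n-C}$. In particular $\dot\ell/\ell$ is bounded. Hence $\ell\ge\delta^C$ and $|\sigma|\le\delta^{n-C}$.

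\textbf{Step 3: An exact trajectory.} We look for $Z^*=Z+d$ with
\[
d(t)=-\int_t^\infty\bigl[X(Z+d)-X(Z)-\sigma\bigr].
\]
The components of $X$ other than $X^\theta$ do not involve $\theta$. For small $\ell$, their Lipschitz constant is bounded independently of $n$. So, for large $n$, the equation for these components is a contraction on functions that are $O(\delta^{n-C})$. The component $\theta$ follows by integration, with the loss of a fixed power of $\delta$. This proves the $L^2$ bound.

Since $\psi-\Psi(Z^*)\to0$ in $\Sigma$, the $L^2$ bound gives $E(\psi)=\lim E(\Psi(Z^*))$. Lemma \ref{en} then yields the bound in $\Sigma$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th3}}]
The laws in (i) follow from Proposition \ref{rig} and \eqref{fg}. If $\Delta V>0$, then $\ddot\ell\le-c\ell$ for large $t$, because $q$ is bounded. This is impossible for a positive function.

For (ii), let $\psi^{(1)},\psi^{(2)}$ be the two solutions, and apply Proposition \ref{rig} to both with the same large $n$. Writing $q^*=x+\xi$ and $\ell^*=\eps he^u$, we get two solutions of \eqref{red} with $\xi=O(e^{-\beta t})$, $u\to0$ and $\dot u$ bounded. The first equation gives $\xi\in C^2_\beta$. The second can be written as
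\[
\frac d{dt}(h\ell^*\dot u)=h\ell^*\,O(e^{-\beta t}),
\]
so $u\in C^2_\beta$ by ($T_1$).

The difference $d$ of the two pairs $(\xi,u)$ therefore satisfies
\[
|\mathcal Dd|\le Ce^{-\beta t}\bigl(|d|+|\dot d|\bigr).
\]
By assumption, $\mathcal D:C^2_\beta\to C^0_\beta$ is an isomorphism. Its inverse has the same bound on every interval $[t_1,\infty)$, because data on this interval extend to $[0,\infty)$ with the same norm. Taking $t_1$ large, we get $d=0$. After multiplying $\psi^{(2)}$ by a constant phase, the two solutions have the same $Z^*$.

Let $v_i=\psi^{(i)}-\Psi(Z^*)$ and $v=v_1-v_2$. Then $\mathcal Lv=F:=\mathcal Q(v_1)-\mathcal Q(v_2)$, and
\[
\|F\|\le C\sum_{i=1,2}\bigl(\ell^{-1}\|v_i\|_{L^4}+\|v_i\|_{L^8}^2\bigr)\|v\|_{L^4}\le\delta^{n/2-C}\|v\|_{L^4}.
\]
On $I=[t,t+1]$, the Strichartz estimate for $H$ gives
\[
\|v\|_{L^4(I\times\R^2)}\le\delta^{-C}\sup_I\|v\|+C\int_I\|F\|.
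\]
Hence $\int_I\|F\|\le\delta^{n/2-C}\sup_I\|v\|$. Proposition \ref{lin}, with $m=m_0$ and $T=\infty$, now shows that $v=0$ for large $t$. Uniqueness for the Cauchy problem completes the proof.
\end{proof}

\appendix

\section{Linearization}

\begin{proof}[\textbf{Proof of Lemma \ref{K}}]
Let $\mathcal A=-iL$ and $\omega(\varphi,\varphi')=\la\varphi,i\varphi'\ra$. By \eqref{alg} and \eqref{pair}, the span of $\mathcal Z$ is invariant under $\mathcal A$, and $\omega$ is non-degenerate on it. Let $P$ be the projection onto its $\omega$-orthogonal complement, along this span. Then $P$ commutes with $\mathcal A$, and $1-P$ has finite rank and a Schwartz kernel. We use Weinstein's coercivity estimate \cite{W} (see also \cite{K}):
\[
\|\varphi\|_L^2:=\la L\varphi,\varphi\ra\ge c\|\varphi\|_{H^1}^2,\qquad\varphi\in PH^1.
\]

The group $e^{s\mathcal A}$ preserves $PH^1$ and $\|\cdot\|_L$, so $\mathcal A$ is skew-adjoint on this Hilbert space. The form $\omega$ identifies $PH^{-1}$ with the dual of $PH^1$, and $\omega(\mathcal A\varphi,\varphi')=-\la L\varphi,\varphi'\ra$. By the Lax-Milgram theorem, $\mathcal A:PH^1\to PH^{-1}$ is an isomorphism.

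Let $|\mathcal A|=(-\mathcal A^2)^{1/2}$. The norms $\|\varphi\|_L$ and $\||\mathcal A|^{-1}\varphi\|_L=\|\mathcal A^{-1}\varphi\|_L$ are equivalent to those of $H^1$ and $H^{-1}$. Since $P$ is bounded on both spaces, interpolation shows that
\[
\mathcal B(\varphi):=\la L|\mathcal A|^{-1}P\varphi,P\varphi\ra
\]
is equivalent to $\|P\varphi\|^2$. It is conserved by $e^{s\mathcal A}$. Define $K$ by $\mathcal B(\varphi)=\la(1+K)\varphi,\varphi\ra$. Then (b) and (c) hold.

It remains to prove (a). For real $\tau$, let $R(\tau)=(\tau-\mathcal A)^{-1}P$, with the inverse taken on the range of $P$. This operator commutes with $|\mathcal A|$, so it is bounded on $L^2$ uniformly in $\tau$. Since $|\mathcal A|^{-1}=\frac2\pi\int_0^\infty(\tau^2-\mathcal A^2)^{-1}d\tau$, we have
\[
1+K=i\mathcal A|\mathcal A|^{-1}P=\frac i\pi\int_0^\infty\bigl(R(\tau)+R(-\tau)\bigr)d\tau
\]
in the strong sense. For $\mathcal A_0=-i(1-\Delta)$ and $R_0(\tau)=(\tau-\mathcal A_0)^{-1}$, the corresponding integral equals $1$.

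Put $G=\mathcal A-\mathcal A_0=iW$. The identities $R=R_0P+R_0GR$ and $R=PR_0+RGR_0$ give
\[
K=P-1+\frac i\pi\int_\R R_0(\tau)\bigl[GP+GR(\tau)G\bigr]R_0(\tau)\,d\tau.
\]
The operator in brackets remains uniformly bounded after multiplication by $\la y\ra^M$ on both sides, because $Q$ decays exponentially. The operator $R_0(\tau)$ is the Fourier multiplier $(\tau+i(1+|\eta|^2))^{-1}$. This symbol and all its derivatives in $\eta$ are $O(\la\tau\ra^{-1})$. Hence $R_0(\tau)$ has norm $O(\la\tau\ra^{-1})$ on every polynomially weighted $L^2$ space. The integral converges absolutely in the norm required by (a).
\end{proof}

\section{An example}

\begin{proof}[\textbf{Proof of Theorem \ref{th2} (iii)}]
Let $\Omega$ be a disc from which two disjoint closed discs have been removed. Let $\rho(x)|dx|$ be its complete metric of curvature $-1$, so that $\Delta\log\rho=\rho^2$. The convex core $\mathcal C$ of $\Omega$ is the compact region bounded by the three simple closed geodesics.

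We recall some classical facts on this surface \cite{Dal,KH}. Its fundamental group is freely generated by the loops around the two discs. The geodesics staying in $\mathcal C$ for all times form a compact hyperbolic set of the geodesic flow. Every infinite reduced word is the forward itinerary of such a geodesic.

Choose a trap satisfying ($V$) with $V=V_0-\rho^2$ near $\mathcal C$, where $V_0$ is a large constant. By Maupertuis' principle, the trajectories in $\mathcal C$ with $\frac14|\dot x|^2+V(x)=V_0$ are these geodesics, after a smooth change of time. On $\mathcal C$,
\[
\Delta V=-2\rho^4-4|\nabla\rho|^2\le-\gamma^2
\]
for some $\gamma>0$. Hence ($T_1$) holds.

It remains to check ($T_2$). The linearized flow preserves the direction of the flow and the tangent space of the energy level. It acts trivially on that direction and on the quotient by that tangent space. On the remaining two-dimensional quotient it has an exponential dichotomy, since hyperbolicity is preserved by a change of time. If $\beta>0$ is smaller than the rate of this dichotomy, each of the three blocks is solvable in $C^0_\beta$. Solving them in turn gives ($T_2$).

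By Theorem \ref{th1}, there is a solution whose center stays within $C\eps^2e^{-\beta t}$ of the chosen geodesic. For small $\eps$, it has the same itinerary.
\end{proof}

\end{document}
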